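\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\begin{document}

\title{On axisymmetric and triaxial uniformly rotating solutions of the
Euler-Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}

\begin{abstract}
We prove that gaseous stars with adiabatic exponent $\gamma\leq 2$, and white
dwarfs, admit no analogue of the Jacobi ellipsoids: a uniformly rotating star
whose figure is convex and symmetric about two perpendicular planes through the
axis must be axisymmetric, whatever its angular velocity. Such a star is
linearly stable against all azimuthal modes $|m|\geq2$, and no continuous
sequence of equilibria with $k$-fold symmetry, $k\geq2$, leads from it to a bar,
a ring or a binary. For large $\gamma$, in contrast, we construct a connected
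family of equilibria which joins the Lane-Emden star to triaxial stars. This
establishes the alternative predicted by Jeans in 1919, apart from the value of
the critical exponent. The main step is an application of moving planes to a
component of the gravitational force.\\

{\it Key Words and Phrases.} Euler-Poisson equations. Stellar rotation.
Jacobi ellipsoids. Bar mode. Moving planes. Free boundary.\\

{\it 2020 Mathematics Subject Classification Numbers.} 35Q85, 35B06, 35R35,
76U05, 85A15.
\end{abstract}

\section{Introduction}

A self-gravitating barotropic gas with density $\rho$, velocity $\vec v$ and
pressure $P=P(\rho)$ moves according to the Euler-Poisson equations
\begin{subequations}\label{EP}
\begin{align}
&\partial_t\rho+\nabla\cdot(\rho\vec v)=0,\\
&\rho\big(\partial_t\vec v+(\vec v\cdot\nabla)\vec v\big)+\nabla P=-\rho\nabla\Phi,\\
&\triangle\Phi=4\pi\mathsf G\rho .
\end{align}
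\end{subequations}
The model case is the $\gamma$-law $P=\mathsf A\rho^\gamma$ with $\gamma>1$. We
write $\vec x=(x,y,z)=(\varpi\cos\phi,\varpi\sin\phi,z)$ and choose units in
which $4\pi\mathsf G=1$. For compactly supported $\rho$ we then have
$\Phi=-\mathcal K\rho$, where
$$\mathcal K\rho(\vec x)=\frac1{4\pi}\int\frac{\rho(\vec x')}{|\vec x-\vec x'|}\,d\vec x'.$$

We study solutions which are at rest in a frame turning about the $z$-axis with
constant angular velocity $\Omega$. They need not be axisymmetric. In terms of
the enthalpy $\mathsf h$ and the effective potential $\Psi$,
$$\mathsf h(\rho)=\int_0^\rho\frac{dP}{\rho},\qquad
\Psi=U+\frac{\Omega^2}{2}\varpi^2,\qquad U=\mathcal K\rho,$$
the system \eqref{EP} becomes the following free boundary problem.\\

{\bf (P) \ Find $\Omega\geq0$ and a continuous, compactly supported
$\rho\geq0$, $\rho\not\equiv0$, such that $\mathsf h(\rho)-\Psi$ is constant on
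each connected component of $\mathfrak D=\{\rho>0\}$.}\\

For a homogeneous liquid the picture is classical \cite{EFE}. Along the sequence
of Maclaurin spheroids, stability against the bar mode $m=2$ is lost at a
certain point, and the triaxial ellipsoids of Jacobi branch off there. This
bifurcation was the starting point of the fission theory of Poincar\'e and
Darwin. J. H. Jeans \cite{Jeans} asked in 1919 whether it survives in a gas. From
an approximate expansion he concluded that it does only if $\gamma$ exceeds
about $2.2$, and that a more compressible star remains axisymmetric until it
sheds matter from its equator. R. A. James \cite{James} obtained the critical
value $2.238$ numerically in 1964, and this was confirmed in \cite{BFG}. Triaxial
figures of stiff polytropes were computed in \cite{IM,HE}. The question matters
for neutron stars, because a rotating triaxial star emits gravitational waves.

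The rigorous theory of a single gaseous star has been developed under the
assumption of axial symmetry. It includes the variational solutions of
J. F. G. Auchmuty and R. Beals \cite{AB} and of Y. Y. Li \cite{Li}, the slowly
rotating solutions of U. Heilig \cite{Heilig}, of J. Jang and T. Makino
\cite{JM1,JM2} and of W. A. Strauss and Y. Wu \cite{SW1}, and the global branches
with differential rotation of \cite{SW2}. The stability criteria of
\cite{LW,CLW} concern axisymmetric perturbations, and non-axisymmetric ones are
listed as an open problem in \cite{CLW}. Without axial symmetry, binary stars
are known \cite{McCann,JS}, and A. M. Liapunov \cite{Liapunov} constructed
figures of a slightly inhomogeneous liquid near the classical ellipsoids. We
know of no proof of either half of Jeans's alternative.

In this article we prove the first half for $\gamma\leq2$, with no restriction on
the speed of rotation, and the second half for large $\gamma$.

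\section{Main results}

\subsection{Assumptions and notations}

Throughout the article we suppose\\

{\bf (AS0):} \quad $P\in C^1(0,\infty)$, $P'>0$, and $\mathsf h$ is finite.\\

\noindent Let $f$ be the inverse function of $\mathsf h$, so that
$f'(\mathsf h(\rho))=\rho/P'(\rho)$. The rigidity results require in addition\\

{\bf (AS1):} \quad $f$ is convex, that is, $P'(\rho)/\rho$ is non-increasing.\\

\noindent For the $\gamma$-law $f(u)$ is proportional to $u^\nu$ with
$\nu=1/(\gamma-1)$, and {\bf (AS1)} means $1<\gamma\leq2$. White dwarfs, for which
$f(u)=c_1(u+c_2u^2)^{3/2}$, satisfy {\bf (AS1)} as well.

\begin{Definition}
A \emph{star} is a solution $(\rho,\Omega)$ of {\bf (P)} whose center of mass is
the origin. It is \emph{spheroidal} if $\rho=\rho(\varpi,z)$ and $\rho$ is
non-increasing in $\varpi$.
\end{Definition}

The normalization loses nothing. Since $\int\rho\nabla\Psi=\int\nabla P=0$ and
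$\int\rho\nabla U=0$, the center of mass lies on the axis whenever $\Omega>0$.

The following condition on the figure of a star holds for every convex domain
symmetric about the planes $x=0$ and $y=0$, in particular for the Jacobi
ellipsoids.\\

{\bf (C):} \quad If $(x,y,z)\in\mathfrak D$, $|x'|\leq|x|$ and $|y'|\leq|y|$, then
$(x',y',z)\in\mathfrak D$.\\

For a given star we use these notations.
\begin{itemize}
\item $M=\int\rho$, \ $T=\frac12\Omega^2\int\rho\varpi^2$ and
$|W|=\frac12\int\rho U$.
\item $V=\rho/P'(\rho)$ in $\mathfrak D$, and $V=0$ elsewhere.
\item For a density perturbation $\sigma$ on $\mathfrak D$ we put
$$\|\sigma\|^2=\int_{\mathfrak D}\frac{\sigma^2}{V},\qquad
Q(\sigma)=\|\sigma\|^2-\int\sigma\,\mathcal K\sigma .$$
This is the second variation of the potential energy in the rotating frame.
\item If the star is axisymmetric, $\mathfrak X$ is the space of real $\sigma$
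with $\|\sigma\|<\infty$ which contain only modes $e^{im\phi}$ with $|m|\geq2$.
\end{itemize}
A set of stars is called connected if the densities are supported in a common
ball and the set is connected for the norm $\sup|\rho|+|\Omega|$. We write
$v_\pm=\max\{\pm v,0\}$.

\subsection{Main results}

\begin{Theorem}\label{T1}
Assume {\bf (AS1)}. Every star which satisfies {\bf (C)} is spheroidal, and in
particular axisymmetric.
\end{Theorem}

\begin{Theorem}\label{T2}
Assume {\bf (AS1)}.
\begin{enumerate}
\item[(1)] For every spheroidal star there is $\kappa<1$ such that
$Q(\sigma)\geq(1-\kappa)\|\sigma\|^2$ for all $\sigma\in\mathfrak X$.
\item[(2)] For every axisymmetric star which is not spheroidal, a ring for
instance, there is $\sigma=\sigma_2(\varpi,z)\sin2\phi$ with $Q(\sigma)<0$.
\item[(3)] Every spheroidal star satisfies $T/|W|<\sqrt{10}-3=0.162\ldots$
\item[(4)] Let $k\geq2$. If a connected set of stars, each invariant under the
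rotation by $2\pi/k$ about the axis, contains one spheroidal star, then all its
members are spheroidal.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{T3}
There is $\gamma_*<\infty$ such that, for the $\gamma$-law with
$\gamma>\gamma_*$, there exists a compact connected set of stars with the
following properties.
\begin{enumerate}
\item[(1)] Each member satisfies {\bf (C)}, has a $C^1$ boundary, and satisfies
the physical vacuum condition $\nabla\Psi\neq0$ on $\partial\mathfrak D$.
\item[(2)] The set contains a Lane-Emden star, with $\Omega=0$. For each
$b\in[\frac{19}{20},1)$ it also contains a star whose semi-axes along $x$ and $y$
are in the ratio $1:b$.
\end{enumerate}
As $\gamma\to\infty$ with $b$ fixed, the rescaled figures of the latter stars
approach the family of Jacobi ellipsoids.
\end{Theorem}

Theorems \ref{T1} and \ref{T2} assume neither smallness of $\Omega$ nor
regularity of $\partial\mathfrak D$, so they apply also to a star on the verge of
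shedding mass. Theorem \ref{T1} says more than the absence of a bifurcation
point, since it also excludes triaxial figures on branches unconnected with the
axisymmetric one. Theorem \ref{T3} shows that Theorem \ref{T1} and Theorem
\ref{T2}\,(4) fail for a stiff gas.

Positivity of $Q$ is the classical criterion of secular stability. The
linearized equations in the rotating frame,
$$\partial_t\sigma+\nabla\cdot(\rho\vec v)=0,\qquad
\partial_t\vec v+2\Omega\,\vec e_z\times\vec v+\nabla(\sigma/V-\mathcal K\sigma)=0,$$
do not couple different modes $m$, and their regular solutions conserve
$\int\rho|\vec v|^2+Q(\sigma)$. By Theorem \ref{T2}\,(1), those with $|m|\geq2$
therefore stay bounded for all time.

The idea of the proof of Theorem \ref{T1} is as follows. The centrifugal term
has the wrong sign for the usual moving plane argument on $\Psi$, as the Jacobi
ellipsoids show. But it is absent from $q=\partial_x\partial_y\Psi$, and for
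convex $f$ this function is a strict supersolution of the linearized equation in
the quadrant $\{x>0,y>0\}$. We show that $q$ is non-negative by moving planes in
the direction $y$ for the force $-\partial_xU$. The linearized equation then
obeys the maximum principle in the quadrant, and its solution $\partial_\phi U$
must vanish.

Section \ref{S3} contains a reflection argument valid for every equation of
state. It shows, with no hypothesis on the shape, that every non-axisymmetric
star rotates faster than a Keplerian bound (Theorem \ref{T4}). Section \ref{S4}
treats the linearized operator in the quadrant. Theorems \ref{T1}, \ref{T2} and
\ref{T3} are proved in Sections \ref{S5}, \ref{S6} and \ref{S7}. Section \ref{S8}
lists what remains open.

\section{Regularity and reflection symmetry}\label{S3}

For any star we have $\Psi\in C^1(\mathbb R^3)$. The function $u=\mathsf h(\rho)$
is continuous, vanishes outside $\mathfrak D$ and has the bounded gradient
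$\nabla\Psi$ in $\mathfrak D$, so it is Lipschitz continuous.

Under {\bf (AS1)}, $f$ is Lipschitz on $[0,\max u]$, and $V$ is bounded and is a
non-decreasing function of $\rho$. Hence $\rho=f(u)$ is Lipschitz,
$U\in C^2(\mathbb R^3)$, and
\begin{equation}\label{basic}
\nabla\rho=V\nabla\Psi\quad\mbox{a.e.},\qquad -\triangle\Psi=\rho-2\Omega^2 .
\end{equation}
The operator $\partial_\phi=x\partial_y-y\partial_x$ commutes with $\mathcal K$
and annihilates $\varpi^2$. Therefore
\begin{equation}\label{psi}
\psi=\mathcal K(V\psi)\qquad\mbox{for}\quad\psi=\partial_\phi U .
\end{equation}

In the rest of this section only {\bf (AS0)} is assumed.

\begin{Theorem}\label{T4}
Let $(\rho,\Omega)$ be a star and let $d$ be the diameter of $\mathfrak D$.
\begin{enumerate}
\item[(1)] $\rho$ is even in $z$ and non-increasing in $|z|$, and
$\partial_z\Psi<0$ for $z>0$. If $\Omega=0$, then $\rho$ is spherically symmetric.
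\item[(2)] If $\Omega^2d^3\leq\mathsf GM$, then the star is spheroidal.
\end{enumerate}
\end{Theorem}

Part (1) is Lichtenstein's theorem \cite{Lichtenstein}, see also \cite{Lindblom},
and we obtain (2) by making his argument with chords quantitative. Equality in
(2) is Kepler's third law for two point masses. In particular the stars of
\cite{JM1} are spheroidal for small $\Omega$.\\

\noindent{\it Proof.} Let $\vec e$ be a unit vector which is vertical or
horizontal, or arbitrary if $\Omega=0$. Put $\Omega_e=\Omega$ if $\vec e$ is
horizontal and $\Omega_e=0$ otherwise, and suppose
$\Omega_e^2\leq M/(4\pi d^3)$. Let $t=\vec e\cdot\vec x$.

By a chord we mean a component of the intersection of a set $\{\rho>c\}$, $c>0$,
with a line parallel to $\vec e$. The two ends of a chord lie in the same
component of $\mathfrak D$ and carry the same density. So the mean of
$\vec e\cdot\nabla\Psi$ over every chord is zero.

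Let $\lambda$ be the supremum of $t$ over the midpoints of all chords, and suppose
that $\lambda>0$. Let $\vec x^\lambda$ be the mirror image of $\vec x$ in
$\{t=\lambda\}$. A chord through a point $\vec x$ of $\Sigma=\{t>\lambda\}$
contains $\vec x^\lambda$. Thus $\eta(\vec x):=\rho(\vec x^\lambda)-\rho(\vec x)\geq0$
in $\Sigma$, and
$$\int_\Sigma(t-\lambda)\eta=\int(\lambda-t)\rho=\lambda M .$$
Let $N(\vec x)$ be the mean of $-\vec e\cdot\nabla\Psi$ over the segment
$[\vec x^\lambda,\vec x]$. It is continuous on $\overline\Sigma$. For
$\vec x,\vec x'\in\Sigma$ put $r_1=|\vec x-\vec x'|$ and
$r_2=|\vec x-(\vec x')^\lambda|$, so that $r_2^2-r_1^2=4(t-\lambda)(t'-\lambda)$.
From
$U(\vec x^\lambda)-U(\vec x)=\frac1{4\pi}\int_\Sigma(r_1^{-1}-r_2^{-1})\eta$ we get
\begin{equation}\label{N}
N(\vec x)=\frac1{2\pi}\int_\Sigma\frac{(t'-\lambda)\,\eta(\vec x')}{r_1r_2(r_1+r_2)}\,d\vec x'
-\lambda\Omega_e^2 .
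\end{equation}
On $\partial\Sigma$ this holds with $\geq$, by Fatou's lemma. If
$\vec x\in\overline{\mathfrak D}$ and $\eta(\vec x')>0$, then
$(\vec x')^\lambda\in\mathfrak D$ and $r_1\leq r_2<d$. Hence
$$N>\lambda\Big(\frac M{4\pi d^3}-\Omega_e^2\Big)\geq0\qquad\mbox{on}\quad
\overline{\mathfrak D}\cap\overline\Sigma .$$
Now take chords whose midpoints approach $\{t=\lambda\}$. A subsequence converges
to a segment $[\vec x^\lambda,\vec x]$, possibly a single point, with
$\vec x\in\overline{\mathfrak D}\cap\overline\Sigma$ and $N(\vec x)=0$. This
contradiction gives $\lambda\leq0$.

The same holds for $-\vec e$. So all midpoints lie on $\{t=0\}$, which means that
$\rho$ is even in $t$ and non-increasing in $|t|$. This gives all the symmetry
statements. Finally, for $\vec e=\vec e_z$ we now have $\eta\geq0$ for every
$\lambda>0$, and \eqref{N} on $\partial\Sigma$ gives $\partial_z\Psi<0$ at
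$z=\lambda$. $\square$

\section{Eigenvalue problem in a quadrant}\label{S4}

In Sections \ref{S4}--\ref{S6} we assume {\bf (AS1)}.

Let $\mathfrak Q=\{x>0,\ y>0\}\subset\mathbb R^3$. For a function $\sigma$ on
$\mathfrak Q$, let $\mathcal K_{\mathfrak Q}\sigma$ be the potential of its
extension which is odd in $x$ and in $y$. The kernel of $\mathcal K_{\mathfrak Q}$
is the Dirichlet Green function of $\mathfrak Q$. It is symmetric, positive, and
smaller than the kernel of $\mathcal K$.

For a star which meets $\mathfrak Q$, let $\kappa>0$ be the largest eigenvalue of
the non-negative Hilbert-Schmidt operator
$\sqrt V\mathcal K_{\mathfrak Q}\sqrt V$ on $L^2(\mathfrak Q)$. Since the kernel
is non-negative, there is an eigenfunction $g\geq0$. Then
$\varphi=\mathcal K_{\mathfrak Q}(\sqrt Vg)$ is bounded and satisfies
\begin{equation}\label{eig}
\mathcal K_{\mathfrak Q}(V\varphi)=\kappa\varphi,\qquad\varphi>0\quad\mbox{in }\mathfrak Q .
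\end{equation}

\begin{Lemma}\label{MP}
If $\kappa<1$, $v$ is bounded and $v\geq\mathcal K_{\mathfrak Q}(Vv)$ in
$\mathfrak Q$, then $v\geq0$ in $\mathfrak Q$.
\end{Lemma}

\noindent{\it Proof.} We have $v_-\leq\mathcal K_{\mathfrak Q}(Vv_-)$. Integrating
against $V\varphi$ gives $\int V\varphi v_-\leq\kappa\int V\varphi v_-$. So
$Vv_-=0$ a.e., and then $v_-=0$. $\square$

\begin{Proposition}\label{P1}
Let $(\rho,\Omega)$ be a star which is even in $x$ and in $y$, and suppose that
$\partial_x\Psi\,\partial_y\Psi\geq0$ in $\mathfrak D\cap\mathfrak Q$. Then
$q=\partial_x\partial_y\Psi=\partial_x\partial_yU$ satisfies
\begin{equation}\label{super}
q>\mathcal K_{\mathfrak Q}(Vq)\qquad\mbox{in }\mathfrak Q .
\end{equation}
Moreover $\kappa\neq1$, and $\kappa<1$ if and only if $q\geq0$ in $\mathfrak Q$.
\end{Proposition}

\noindent{\it Proof.} Consider the distribution
$\mu=\partial_x\partial_y\rho-Vq$ in $\mathfrak Q$.

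First we show that $\mu\geq0$. Extend $f$ by zero to negative arguments, which
keeps it convex, and mollify it with a kernel supported in $(1/j,2/j)$. This gives
smooth convex functions $f_j$ which vanish near $0$, such that $f_j(u)\to\rho$
and $f_j'(u)\to V$ pointwise and boundedly. The function $f_j(u)$ is of class
$C^2$ with compact support in $\mathfrak D$, and in $\mathfrak Q$
$$\partial_x\partial_yf_j(u)=f_j'(u)q+f_j''(u)\,\partial_x\Psi\,\partial_y\Psi\geq f_j'(u)q .$$
Letting $j\to\infty$ we get $\mu\geq0$.

Next we show that $\mu\neq0$. This needs care when $f$ is linear, since $\mu$ is
then carried by $\partial\mathfrak D$. Let $\vec x_0\in\partial\mathfrak D$
maximize $z+\epsilon(x+y)$ on $\overline{\mathfrak D}$. By evenness
$x_0,y_0\geq0$. For small $\epsilon>0$ we have $z_0>0$, so
$\partial_z\Psi(\vec x_0)<0$ by Theorem \ref{T4}. Take a neighborhood $O$ of
$\vec x_0$ which is a box in the coordinates $(x,y,\Psi)$.

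By {\bf (P)}, every component of $\mathfrak D$ is a component of some set
$\{\Psi>c\}$. If it meets $O$, it does so exactly in the connected set
$O\cap\{\Psi>c\}$. These sets are nested, so only one component meets $O$, and
$$\mathfrak D\cap O=\{\Psi>\Psi(\vec x_0)\}\cap O .$$
By the choice of $\vec x_0$, the vector $\nabla\Psi(\vec x_0)$ is then a negative
multiple of $(\epsilon,\epsilon,1)$. Thus $\partial_x\Psi<0$ and $\partial_y\Psi<0$
near $\vec x_0$, and $\vec x_0\in\mathfrak Q$ because $\Psi$ is even in $x$ and $y$.
By \eqref{basic},
$$\mu=\partial_y(V\partial_x\Psi)-Vq=\partial_x\Psi\,\partial_yV .$$
Near $\vec x_0$ the lines parallel to the $y$-axis cross $\partial\mathfrak D$,
passing from $V>0$ to $V=0$. So $\partial_yV\neq0$ there, and $\mu\neq0$.

The function $q-\mathcal K_{\mathfrak Q}(Vq)$ is continuous, vanishes on
$\partial\mathfrak Q$ and at infinity, and has Laplacian $-\mu$. The strong maximum
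principle gives \eqref{super}. Integrating \eqref{super} against $V\varphi$, we find
$$(1-\kappa)\int_{\mathfrak Q}V\varphi q>0 .$$
So $\kappa\neq1$, and $q\geq0$ implies $\kappa<1$. The converse follows from
\eqref{super} and Lemma \ref{MP}. $\square$

\section{Non-existence of triaxial figures: Proof of Theorem \ref{T1}}\label{S5}

We use the following form of the theorem of Gidas, Ni and Nirenberg, due to
H. Berestycki and L. Nirenberg \cite[Theorem 1.3]{BN}. It requires no regularity
of the boundary.

\begin{quote}
Let $D$ be a bounded domain which is symmetric about $\{x=0\}$ and convex in the
$x$-direction, and let $F$ be Lipschitz. If $u\in C^2(D)\cap C(\overline D)$
satisfies $-\triangle u=F(u)$ and $u>0$ in $D$, and $u=0$ on $\partial D$, then
$u$ is even in $x$ and $\partial_xu<0$ in $D\cap\{x>0\}$.
\end{quote}

Let $(\rho,\Omega)$ satisfy {\bf (C)}. By Theorem \ref{T4}\,(1), $\mathfrak D$ is
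connected and contains the origin. We apply the quoted theorem to
$-\triangle u=f(u)-2\Omega^2$ in the directions $x$ and $y$. It follows that $\rho$
and $V$ are even in $x$ and $y$ and non-increasing in $|x|$ and $|y|$, and that
\begin{equation}\label{mono}
\partial_x\Psi<0\quad\mbox{in }\mathfrak D\cap\{x>0\},\qquad
\partial_y\Psi<0\quad\mbox{in }\mathfrak D\cap\{y>0\}.
\end{equation}
In particular Proposition \ref{P1} applies. The key step is

\begin{Proposition}\label{P2}
If a star satisfies {\bf (C)}, then $q\geq0$ in $\mathfrak Q$, and hence $\kappa<1$.
\end{Proposition}

\noindent{\it Proof.} Put $g=-\partial_xU$ and $F=-V\partial_x\Psi$. Both are odd in
$x$ and even in $y$, and $g=\mathcal KF$ by \eqref{basic}. By \eqref{mono},
\begin{equation}\label{F}
F=V\cdot(g-\Omega^2x)_+\qquad\mbox{for }x>0 .
\end{equation}
We regard this as a nonlinear equation for $g$, in which $V$ is a given
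coefficient and the centrifugal term does not depend on $y$. We apply moving
planes to it, in the integral form of \cite{CLO}.

For $\lambda>0$ let $\mathfrak Q_\lambda=\{x>0,\ y>\lambda\}$, with Green operator
$\mathcal K_\lambda$. Write $v^\lambda(x,y,z)=v(x,2\lambda-y,z)$ and
$w_\lambda=g^\lambda-g$. In $\mathfrak Q_\lambda$ we have $V^\lambda\geq V$, so
\eqref{F} gives
\begin{equation}\label{w}
w_\lambda=\mathcal K_\lambda(F^\lambda-F),\qquad F^\lambda-F\geq-V\,(w_\lambda)_- .
\end{equation}
Let $E_\lambda=\{\vec x\in\mathfrak D\cap\mathfrak Q_\lambda: w_\lambda<0\}$. Since
$\mathcal K1_E\leq C|E|^{2/3}$ for every measurable set $E$, \eqref{w} implies
$$\sup_{\mathfrak Q_\lambda}\,(w_\lambda)_-\leq C\|V\|_{L^\infty}|E_\lambda|^{2/3}
\sup_{\mathfrak Q_\lambda}\,(w_\lambda)_- .$$
So there is $\delta>0$ such that every $\lambda$ with $|E_\lambda|<\delta$ belongs to
$$\Lambda=\{\lambda>0: w_\lambda\geq0\mbox{ in }\mathfrak Q_\lambda\}.$$
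In particular $\Lambda$ contains all large $\lambda$. It is closed in $(0,\infty)$
by continuity.

We show that $\Lambda$ is open. Let $\lambda\in\Lambda$. Then $F^\lambda-F\geq0$ in
$\mathfrak Q_\lambda$ by \eqref{w}. Since $F$ is even in $y$,
$$\int_{\mathfrak Q_\lambda}(F^\lambda-F)=\int_{\{x>0,\ |y|<\lambda\}}F>0,$$
where we used \eqref{mono} and $\vec0\in\mathfrak D$. Hence $w_\lambda>0$ everywhere
in $\mathfrak Q_\lambda$. As $\lambda'\to\lambda$, the indicator function of
$E_{\lambda'}$ therefore tends to zero at every point off the plane $y=\lambda$.
So $|E_{\lambda'}|\to0$, and $\lambda'\in\Lambda$ for $\lambda'$ near $\lambda$.

Thus $\Lambda=(0,\infty)$. This means that $g$ is non-increasing in $y$ on
$\mathfrak Q$, that is, $q=-\partial_yg\geq0$. $\square$\\

\noindent{\it Proof of Theorem \ref{T1}.} The bounded function $\psi=\partial_\phi U$
is odd in $x$ and in $y$, so \eqref{psi} reads
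$\psi=\mathcal K_{\mathfrak Q}(V\psi)$. By Proposition \ref{P2} we may apply Lemma
\ref{MP} to $\psi$ and to $-\psi$, which gives $\psi=0$. Hence $U$ and
$\rho=-\triangle U$ are axisymmetric. As $\rho$ is non-increasing in $|x|$, the star
is spheroidal. $\square$

\section{Stability and absence of branching: Proof of Theorem \ref{T2}}\label{S6}

\subsection{The criterion $\kappa<1$}

\begin{Proposition}\label{P3}
An axisymmetric star has $\kappa<1$ if it is spheroidal, and $\kappa>1$ otherwise.
\end{Proposition}

\noindent{\it Proof.} A spheroidal star satisfies {\bf (C)}, so $\kappa<1$ by
Proposition \ref{P2}. For any axisymmetric star we have, with $s=\varpi^2$,
$$\partial_x\Psi\,\partial_y\Psi=4xy(\partial_s\Psi)^2,\qquad q=4xy\,\partial_s^2\Psi ,$$
so Proposition \ref{P1} applies. If $\kappa\leq1$, it shows that $\Psi$ is convex in
$s$ for each $z$. On a component of $\{s\geq0:\rho>0\}$ the function $u$ is then
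convex and positive, and it vanishes at the right end. So it is decreasing there
and cannot vanish at the left end, which must therefore be $s=0$. Hence the star is
spheroidal. $\square$

\subsection{The second variation}

\noindent{\it Proof of (1).} Let $\chi\in\dot H^1(\mathbb R^3)$ be odd in $x$ and $y$.
By the definition of $\kappa$,
$$\int|\nabla\mathcal K(V\chi)|^2=\int V\chi\,\mathcal K(V\chi)\leq\kappa\int V\chi^2 .$$
Since $\int V\chi^2=\int\nabla\chi\cdot\nabla\mathcal K(V\chi)$, it follows that
\begin{equation}\label{hardy}
\int V\chi^2\leq\kappa\int|\nabla\chi|^2 .
\end{equation}
Now let $\chi$ be $\chi_m(\varpi,z)\cos m\phi$ or $\chi_m(\varpi,z)\sin m\phi$ with
$m\geq2$. Replacing it by $\chi_m\sin2\phi$ does not change the left side of
\eqref{hardy} and does not increase the right side. So \eqref{hardy} holds for these
functions, and by orthogonality for $\chi=\mathcal K\sigma$ with
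$\sigma\in\mathfrak X$. Then
$$\int|\nabla\chi|^2=\int\sigma\chi\leq\|\sigma\|\Big(\kappa\int|\nabla\chi|^2\Big)^{1/2},$$
that is, $\int\sigma\mathcal K\sigma\leq\kappa\|\sigma\|^2$. Here $\kappa<1$ by
Proposition \ref{P3}. $\square$\\

\noindent{\it Proof of (2).} Extend $\varphi$ of \eqref{eig} oddly in $x$ and $y$, and
let $\tilde\varphi$ be its $\sin2\phi$ component. It is non-zero on
$\mathfrak D\cap\mathfrak Q$ because $\varphi>0$ in $\mathfrak Q$, and it satisfies
$\mathcal K(V\tilde\varphi)=\kappa\tilde\varphi$. So
$Q(V\tilde\varphi)=(1-\kappa)\int V\tilde\varphi^2<0$ by Proposition \ref{P3}. $\square$

\subsection{The ratio $T/|W|$}

We combine (1) with the classical virial relations, for which see \cite{EFE}. Let
$K=1/(4\pi|\vec x|)$ and $S=\varpi^2/|\vec x|^2$, and put
$$S_n=\frac1{2|W|}\iint\rho(\vec x)\rho(\vec x')\,(KS^n)(\vec x-\vec x')\,d\vec x\,d\vec x' .$$
Then $S_0=1$, and $S_2\geq S_1^2$ by the Cauchy-Schwarz inequality.

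The vector field $X=x\partial_x+y\partial_y-2z\partial_z$ is divergence free, so
$\int\rho X\Psi=\int XP=0$. Since $XK=(2-3S)K$, this says
$$2T=(3S_1-2)|W| .$$
Next let $Y=y\partial_x+x\partial_y$. The function
$\sigma=Y\rho=\varpi\,\partial_\varpi\rho\,\sin2\phi$ is a non-zero element of
$\mathfrak X$, and $\sigma/V=Y\Psi$. We integrate by parts and symmetrize in
$\vec x,\vec x'$, which is justified by smoothing $K$. This gives
$$Q(\sigma)=-\frac{\Omega^2}2\int\rho\,Y^2\varpi^2
-\frac12\iint\rho(\vec x)\rho(\vec x')\,(Y^2K)(\vec x-\vec x')\,d\vec x\,d\vec x' .$$
Here $Y^2\varpi^2=4\varpi^2$ and $Y^2K=(3S^2\sin^22\phi-2S)K$. By axial symmetry
$\sin^22\phi$ may be replaced by $\frac12$. Therefore
$$0<\frac{Q(\sigma)}{|W|}=2S_1-\frac32S_2-\frac{4T}{|W|}\leq4-4S_1-\frac32S_1^2 .$$
So $3S_1<2\sqrt{10}-4$, and $T/|W|<\sqrt{10}-3$. This proves (3).

\subsection{Connected sets of stars}

The set of spheroidal stars is closed. To prove (4), let $(\rho_n,\Omega_n)$ be
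$k$-fold symmetric stars, supported in a fixed ball, which converge to a spheroidal
star $(\rho,\Omega)$. We must show that they are spheroidal for large $n$. If
$\Omega=0$ this follows from Theorem \ref{T4}\,(2). So let $\Omega>0$. Note that
$\Psi_n\to\Psi$ in $C^1_{\rm loc}$ and that the $V_n$ are uniformly bounded.

We claim that $V_n\to V$ a.e. This is clear in $\mathfrak D$. Suppose that
$\vec x\notin\mathfrak D$ belongs to infinitely many $\mathfrak D_n$. Let $\vec x_n$
maximize $\rho_n$ on the component of $\mathfrak D_n$ which contains $\vec x$. Then
$\nabla\Psi_n(\vec x_n)=0$, and $\rho_n(\vec x_n)\geq2\Omega_n^2$ by \eqref{basic}. So
every limit point of $\vec x_n$ is a critical point of $\Psi$ in $\mathfrak D$. By
\eqref{mono} and Theorem \ref{T4}\,(1) it is the origin. Passing to the limit in
$$\mathsf h(\rho_n(\vec x))-\Psi_n(\vec x)=\mathsf h(\rho_n(\vec x_n))-\Psi_n(\vec x_n),$$
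we get $\Psi(\vec x)=c:=\Psi(\vec0)-\mathsf h(\rho(\vec0))$. The Laplacian of a $C^2$
function vanishes a.e.\ on each level set, whereas $\triangle\Psi=2\Omega^2>0$ outside
$\mathfrak D$. So $\{\Psi=c\}\setminus\mathfrak D$ is a null set, and the claim follows.

Suppose that $\psi_n=\partial_\phi U_n\neq0$ for infinitely many $n$. By \eqref{psi}
the functions $\psi_n/\sup|\psi_n|$ are bounded in $C^1$ and decay uniformly at
infinity. A subsequence converges uniformly to some $\psi\neq0$ with
$\psi=\mathcal K(V\psi)$. This function contains only modes
$m\in k\mathbb Z\setminus\{0\}$. So $V\psi$ is a non-zero element of $\mathfrak X$ with
$Q(V\psi)=0$, contrary to (1).

Hence $\rho_n$ is axisymmetric for large $n$. By dominated convergence the operators
$\sqrt{V_n}\mathcal K_{\mathfrak Q}\sqrt{V_n}$ converge in the Hilbert-Schmidt norm, so
$\kappa_n\to\kappa<1$. Proposition \ref{P3} shows that $\rho_n$ is spheroidal. The proof
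of Theorem \ref{T2} is complete.

\section{Triaxial figures of a stiff gas: Proof of Theorem \ref{T3}}\label{S7}

After a change of the unit of length we may take $f(u)=u^\nu$, where
$\nu=1/(\gamma-1)$ is small. As in the numerical method of I. Hachisu \cite{Hachisu},
we prescribe the axes of the star and treat the centrifugal coefficient as an unknown.
At first we allow different coefficients in the directions $x$ and $y$, and at the end
we choose the axes so that they agree.

\subsection{Homogeneous ellipsoids}

Let the semi-axes $a=(a_1,a_2,a_3)$ range over the rectangle
$$\mathfrak A=\Big\{a_1=1,\quad\tfrac{19}{20}\leq a_2\leq1,\quad\tfrac12\leq a_3\leq1\Big\}.$$
We use the variables $\xi$ defined by $\vec x=(a_1\xi_1,a_2\xi_2,a_3\xi_3)$. Let
$r=|\xi|$ and $B=\{r<1\}$, let $dS$ be the area measure of $\partial B$, and let
$\mathcal K_a=(-\sum a_i^{-2}\partial_{\xi_i}^2)^{-1}$ be the operator $\mathcal K$ in
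these variables. With $\langle\cdot\rangle$ the mean over unit vectors $\theta$, put
$$\beta(\theta)=\Big(\sum\frac{\theta_i^2}{a_i^2}\Big)^{-1}\leq1,\qquad
\beta_i=\langle\beta\theta_i^2\rangle,\qquad
\beta_{12}=\langle\beta\theta_1^2\theta_2^2\rangle,\qquad J(a)=3\beta_{12}-\beta_3 .$$

Fourier inversion in polar coordinates gives the plane wave formula
$\mathcal K_a\sigma(\xi)=\frac1{2\pi}\langle\beta(\theta)R\sigma(\theta,\theta\cdot\xi)\rangle$,
where $R\sigma(\theta,t)$ is the Radon transform. For $|t|<1$ the Radon transform of
$1_B$ is $\pi(1-t^2)$. For a spherical harmonic $Y_n$ of degree $n$, that of $Y_ndS$ is
$2\pi Y_n(\theta)P_n(t)$ by the Funk-Hecke formula, $P_n$ being the Legendre polynomial.
So for $r\leq1$
\begin{equation}\label{ell}
\mathcal K_a1_B=\frac12\langle\beta\rangle-\frac12\sum\beta_i\xi_i^2,\qquad
\mathcal K_a(Y_ndS)=\langle\beta(\theta)Y_n(\theta)P_n(\theta\cdot\xi)\rangle .
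\end{equation}
On $\partial B$ the last expression is $1/(2n+1)$ times the orthogonal projection of
$\beta Y_n$ onto the harmonics of degree $n$. Define
$$L_ah=\beta_3^{-1}\mathcal K_a(h\,dS).$$
As an operator on $L^2(\partial B)$, it preserves the space $\mathcal H_n$ of harmonics
of degree $n$, and
\begin{equation}\label{L}
\|L_a|_{\mathcal H_n}\|\leq\frac1{(2n+1)\beta_3},\qquad
L_a(\xi_1\xi_2)=\frac{3\beta_{12}}{\beta_3}\,\xi_1\xi_2 .
\end{equation}
We have $\partial_\phi1_B=(a_1^{-2}-a_2^{-2})xy\,dS$, where
$\partial_\phi=x\partial_y-y\partial_x$ as before. Applying $\partial_\phi$ to the first
formula of \eqref{ell} therefore yields
\begin{equation}\label{id}
\beta_1a_1^{-2}-\beta_2a_2^{-2}=3\beta_{12}(a_1^{-2}-a_2^{-2}).
\end{equation}

\begin{Lemma}\label{num}
For $a\in\mathfrak A$ and $n\geq4$ we have $\|L_a|_{\mathcal H_n}\|\leq0.95$. Moreover
$J>0$ if $a_3=\frac12$, and $J<0$ if $a_3=1$.
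\end{Lemma}

\noindent{\it Proof.} At $a=(1,1,\frac12)$ we have $\beta=1/(1+3\theta_3^2)$. With
$I=\langle\beta\rangle=\pi/(3\sqrt3)$,
$$\beta_3=\frac{1-I}3=0.1318\ldots,\qquad3\beta_{12}=\frac{2I}3-\frac14=0.1530\ldots,
\qquad\beta_1=0.236\ldots$$
At $a=(1,1,1)$ we have $\beta_3=\frac13$ and $3\beta_{12}=\frac15$. The function $\beta$
increases with $a_3$, and lowering $a_2$ from $1$ multiplies it by a factor between
$a_2^2>0.9$ and $1$. Hence $\beta_3>0.118$ on $\mathfrak A$, which gives the first claim
by \eqref{L}. Also $J>0.9\times0.153-0.132>0$ for $a_3=\frac12$, and $J<0.2-0.3$ for
$a_3=1$. $\square$

\subsection{Solutions with prescribed axes}

Let $e_1,e_2,e_3$ be the unit vectors of the $\xi$-space. The function
$$\mathcal Iv=v-v(e_3)-\sum_{i=1,2}\big(v(e_i)-v(e_3)\big)\xi_i^2$$
vanishes at $e_1,e_2,e_3$. Put $u_a=\mathcal I\mathcal K_a1_B$. By \eqref{ell},
$u_a=\frac12\beta_3(1-r^2)$ in $B$. Since $u_a\in C^1_{\rm loc}$ depends continuously on
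$a$, there are $R_0>1$ and $c>0$ such that $\partial_ru_a\leq-2c$ for
$\frac12\leq r\leq R_0$ and all $a\in\mathfrak A$.

Let $\mathfrak E$ be the H\"older space $C^{1/2}(\{r\leq R_0\})$. Let $\mathfrak E_0$ be
the subspace of functions even in each $\xi_i$, and $\mathfrak E_1$ that of functions odd
in $\xi_1$ and $\xi_2$ and even in $\xi_3$. For $u\in\mathfrak E_0$ put $\rho=u^\nu$ and
$V=\nu u^{\nu-1}$ where $r\leq R_0$ and $u>0$, and $\rho=V=0$ elsewhere. We call $u$
\emph{monotone} if $\rho$ is non-increasing in $|\xi_1|$ and in $|\xi_2|$. With
$U=\mathcal K_a\rho$, define
\begin{equation}\label{Tmap}
\mathfrak T(u)=\mathcal IU=U+\frac12(\varepsilon_1x^2+\varepsilon_2y^2)-U(e_3),\qquad
\varepsilon_i=\frac{2(U(e_3)-U(e_i))}{a_i^2}.
\end{equation}
For $\rho=1_B$ the coefficients are $\varepsilon_i^0=(\beta_i-\beta_3)/a_i^2$, and
\eqref{id} gives
\begin{equation}\label{jac}
\varepsilon_1^0-\varepsilon_2^0=(1-a_2^{-2})J(a).
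\end{equation}
So for $a_2<1$ the equation $J(a)=0$ describes the Jacobi ellipsoids.

\begin{Lemma}\label{lim}
Let $\nu_j\to0$ and $a^j\to a$, and let $u_j\in\mathfrak E_0$ converge uniformly to
$u_a$. Let $\rho_j,V_j,U_j,\mathfrak T_j$ be the corresponding objects.
\begin{enumerate}
\item[(1)] $U_j\to\mathcal K_a1_B$ and $\mathfrak T_j(u_j)\to u_a$ in $C^1(\{r\leq R_0\})$.
\item[(2)] If $u_j\to u_a$ in the Lipschitz norm, then the operators
$h\mapsto\mathcal K_{a^j}(V_jh)$ converge to $L_a$ in the operator norm of $\mathfrak E$.
The operator $L_a$ is compact on $\mathfrak E$ and norm continuous in $a$.
\item[(3)] If moreover the $u_j$ are monotone, so is $\mathfrak T_j(u_j)$ for large $j$.
\end{enumerate}
\end{Lemma}

\noindent{\it Proof.} (1) holds because $\rho_j\to1_B$ in $L^4$.

(2) For $r\leq\frac12$ we have $V_j\to0$ uniformly. On each ray, for $r\geq\frac12$ and
large $j$, we have $\partial_ru_j\leq-c$ and $V_j=\partial_r\rho_j/\partial_ru_j$ a.e.
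There $\rho_j$ is non-increasing and tends to $1_{\{r<1\}}$, while $\partial_ru_j$ tends
uniformly to $\partial_ru_a$, which equals $-\beta_3$ at $r=1$. So the measures
$V_jr^2dr$ on the rays have uniformly bounded mass and converge weakly to
$\delta_{r=1}/\beta_3$. Hence $V_j\,d\xi\to dS/\beta_3$ weakly, and the integral of $V_j$
over any ball of radius $\ell$ is at most $C\ell^2$.

The last bound gives $\sup_\xi\int|\xi-\xi'|^{-7/4}V_j(\xi')\,d\xi'\leq C$. In view of
$$\big|\,|p|^{-1}-|p'|^{-1}\big|\leq|p-p'|^{3/4}\big(|p|^{-7/4}+|p'|^{-7/4}\big),$$
we obtain $\|\mathcal K_{a^j}(V_jh)\|_{C^{3/4}}\leq C\sup|h|$. The same bound holds for
$L_a$, which is thus compact.

Let $h_j$ be any bounded sequence in $\mathfrak E$. Along a subsequence it converges
uniformly to some $h$. Then $\mathcal K_{a^j}(V_jh_j)$, $L_{a^j}h_j$ and $L_ah_j$ all
converge to $L_ah$ as distributions. They are bounded in $C^{3/4}$, so they converge in
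$\mathfrak E$. This proves (2).

(3) By (1), $\mathfrak T_j(u_j)<0$ on $r=R_0$ for large $j$. So it suffices to show that
$\partial_x\mathfrak T_j(u_j)<0$ wherever $x>0$ and $\mathfrak T_j(u_j)>0$; the variable
$y$ is treated in the same way. If this fails along a subsequence, there are points
$\vec x_j$ with $x_j>0$, converging to a point $\vec x_*$ of the closed ellipsoid $E$
with semi-axes $a$, such that
\begin{equation}\label{contra}
\limsup_{j\to\infty}\frac{-\partial_xU_j(\vec x_j)}{x_j}\leq\varepsilon_1^0<\frac{\beta_1}{a_1^2}.
\end{equation}
Let $r_1$ and $r_2$ be the distances from $\vec x$ to $\vec x'$ and to its mirror image
in $\{x=0\}$. In the original variables,
$$\frac{-\partial_xU_j(\vec x)}{x}=\frac1\pi\int_{x'>0}\frac{x'}{r_1r_2(r_1+r_2)}\,
(-\partial_x\rho_j)(\vec x')\,d\vec x' .$$
The kernel is non-negative and lower semicontinuous. The measures $-\partial_x\rho_j$ are
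non-negative on $\{x'>0\}$ and converge vaguely to $-\partial_x1_E$. So the lower limit of
these integrals at $\vec x_j$ is at least the corresponding integral for $1_E$ at
$\vec x_*$.

The measure $-\partial_x1_E$ has surface density at most $Cx'$, and $r_2\geq x'$, so the
integrand on $\partial E$ is at most $C/r_1$. The integral for $1_E$ is therefore
continuous on $\{x\geq0\}$. By \eqref{ell} it equals $\beta_1/a_1^2$ inside $E$, hence also
at $\vec x_*$. This contradicts \eqref{contra}. $\square$

\begin{Proposition}\label{P4}
For all small $\nu>0$ and all $a\in\mathfrak A$, the map $\mathfrak T$ has a monotone fixed
point $u_{\nu,a}\in\mathfrak E_0$ which depends continuously on $a$. As $\nu\to0$ it tends to
$u_a$ in $C^1$, uniformly in $a$. It is axisymmetric if $a_2=1$, and spherically symmetric if
$a=(1,1,1)$.
\end{Proposition}

\noindent{\it Proof.} Consider the compact operator $A_a=\mathcal IL_a$ on $\mathfrak E_0$.
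Suppose that $A_ah=\lambda h$ with $|\lambda|>0.95$. The operator $\mathcal I$ changes a
function only by a quadratic polynomial. So by Lemma \ref{num} the components of
$h|_{\partial B}$ of degree $n\geq4$ vanish, and by parity $h=\sum c_i\xi_i^2$ on
$\partial B$. But $h(e_i)=0$. Thus $h=0$ on $\partial B$, and $h=\lambda^{-1}A_ah=0$.

The spectral radius of $A_a$ is therefore at most $0.95$. By continuity in $a$, the
resolvents are uniformly bounded on the circle $|\lambda|=0.96$. Consequently the norms
$$|h|_a=\sup_{n\geq0}\,0.96^{-n}\|A_a^nh\|_{\mathfrak E}$$
are equivalent to $\|h\|_{\mathfrak E}$ uniformly in $a$, and $|A_ah|_a\leq0.96\,|h|_a$.

If $V_t$ corresponds to $(1-t)\tilde u+tu$, then
$$\mathfrak T(u)-\mathfrak T(\tilde u)=\int_0^1\mathcal I\mathcal K_a\big(V_t\,(u-\tilde u)\big)\,dt .$$
By Lemma \ref{lim}\,(2),\,(3) and the compactness of $\mathfrak A$, there is $\epsilon>0$ with
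the following property. For $\nu\leq\epsilon$ and $a\in\mathfrak A$, on the set
$\|u-u_a\|_{\rm Lip}\leq\epsilon$, the map $\mathfrak T$ has Lipschitz constant at most $0.98$
for $|\cdot|_a$ and preserves monotonicity.

By Lemma \ref{lim}\,(1) there is $\delta\in(0,\epsilon]$ such that
$\|\mathfrak T(u)-u_a\|_{\rm Lip}\leq\epsilon$ whenever $|u-u_a|_a\leq\delta$ and
$\nu\leq\delta$. The same lemma shows that $|\mathfrak T(u_a)-u_a|_a\to0$ uniformly as
$\nu\to0$. Once this quantity is less than $0.02\,\delta$, the map $\mathfrak T$ is a
contraction of the closed set
$$\{u\in\mathfrak E_0:\ u\mbox{ is monotone},\ \|u-u_a\|_{\rm Lip}\leq\epsilon,\ |u-u_a|_a\leq\delta\}$$
into itself.

The fixed point is the limit of the iterates $\mathfrak T^n(u_a)$, uniformly in $a$. So it
inherits their continuity in $a$ and their symmetries. Finally
$|u_{\nu,a}-u_a|_a\leq50\,|\mathfrak T(u_a)-u_a|_a\to0$, and Lemma \ref{lim}\,(1) upgrades this
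to convergence in $C^1$. $\square$\\

For small $\nu$ the function $u_{\nu,a}$ is positive for $r\leq\frac12$, has negative radial
derivative for $r\geq\frac12$, and is negative at $r=R_0$. Hence its density is continuous on
$\mathbb R^3$, and $\mathfrak D$ is a $C^1$ domain on whose boundary $\nabla u_{\nu,a}\neq0$.
This domain satisfies {\bf (C)}. Its semi-axes are exactly $a_1,a_2,a_3$, because
$u_{\nu,a}(e_i)=0$. By \eqref{Tmap} we have a star as soon as
$\varepsilon_1=\varepsilon_2\geq0$, with $\Omega^2=\varepsilon_1$.

\subsection{The Jacobi branch}

Let $\tau_\nu(a)=\varepsilon_1-\varepsilon_2$, evaluated at $u_{\nu,a}$. It is continuous on
$\mathfrak A$ and vanishes for $a_2=1$. As $\nu\to0$ it converges uniformly to \eqref{jac}.

\begin{Lemma}\label{zero}
If $\nu_j\to0$, $a^j\to a$, $a^j_2<1$ and $\tau_{\nu_j}(a^j)=0$, then $J(a)=0$.
\end{Lemma}

\noindent{\it Proof.} The function $\psi_j=\partial_\phi u_{\nu_j,a^j}$ belongs to
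$\mathfrak E_1$, and it is non-zero because $a_2^j\neq a_1^j$. Since
$\varepsilon_1=\varepsilon_2$, differentiating \eqref{Tmap} gives
$\psi_j=\mathcal K_{a^j}(V_j\psi_j)$. By Lemma \ref{lim}\,(2), $1-L_a$ is not invertible on
$\mathfrak E_1$. As $L_a$ is compact, $h=L_ah$ for some $h\in\mathfrak E_1$ with
$h|_{\partial B}\neq0$. By parity, $h|_{\partial B}$ is a multiple of $\xi_1\xi_2$ plus harmonics
of degree $n\geq4$. The latter vanish by Lemma \ref{num}, and \eqref{L} gives
$3\beta_{12}=\beta_3$. $\square$\\

\noindent{\it Proof of Theorem \ref{T3}.} By Lemmas \ref{num} and \ref{zero}, for small $\nu$ the
function $\tau_\nu$ has no zero with $a_2<1$ in a fixed neighborhood of the sides $a_3=\frac12$
and $a_3=1$ of $\mathfrak A$. By \eqref{jac} it has opposite signs at the two corners where
$a_2=\frac{19}{20}$. So it has opposite signs on these two sides as long as $a_2<1$.

If a continuous function on a rectangle is positive on one side and negative on the opposite
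side, its zero set contains a compact connected set joining the other two sides. We apply this to
$\mathfrak A\cap\{a_2\leq1-1/n\}$ and take a Hausdorff limit as $n\to\infty$. We obtain a compact
connected set $\Gamma\subset\{\tau_\nu=0\}$ which joins the side $a_2=\frac{19}{20}$ to the side
$a_2=1$ and avoids the side $a_3=1$. Let $\Gamma'$ be the union of $\Gamma$ and the side $a_2=1$.
It is compact and connected, and $\varepsilon_1=\varepsilon_2$ on it.

It remains to check the sign of $\varepsilon_1$. At $a=(1,1,1)$ the solution is spherical and
$\varepsilon_1=0$, so it is a Lane-Emden star. Conversely, if $\varepsilon_1=0$ at a point of
$\Gamma'$, the solution is spherical by Theorem \ref{T4}\,(1), and the point is $(1,1,1)$. The set
$\Gamma'\setminus\{(1,1,1)\}$ is connected, and at its point $(1,1,\frac12)$ the number
$\varepsilon_1$ is close to $\beta_1-\beta_3>0$. Hence $\varepsilon_1>0$ on this set.

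Thus $\Gamma'$ parametrizes a compact connected set of stars with the properties (1) and (2). The
last assertion of the theorem follows from Proposition \ref{P4} and Lemma \ref{zero}. $\square$

\section{Discussion}\label{S8}

We have not located the critical exponent. The constant $\gamma_*$ is not explicit, and the range
$2<\gamma\leq\gamma_*$ is left open. The value $2$ is the natural limit of our method, since both
the inequality $\mu\geq0$ and the monotonicity of $V$ use the convexity of $f$.

Some condition on the figure is necessary in Theorem \ref{T1}, because binary stars exist
\cite{McCann,JS}. We do not know whether convexity of $\mathfrak D$ alone suffices, without the two
planes of symmetry, when $\Omega^2d^3>\mathsf GM$. A related gap is that Theorem \ref{T2} says nothing
about the modes $m=0$ and $|m|=1$, which is the reason for the $k$-fold symmetry in its part (4).
Stability for $m=0$ depends on the equation of state even without rotation; see \cite{LW,CLW}.

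\end{document}
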